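# The Navier–Stokes equations with white-noise Dirichlet boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Navier–Stokes equations in a two- or three-dimensional channel when the tangential velocity of one wall is smooth in space and white in time. This noise is critical for the Navier–Stokes scaling. In general the natural approximations diverge. If the noise amplitude is below an absolute threshold, they converge up to a positive stopping time once an explicit, logarithmically divergent slip is added to the boundary condition. In two dimensions the lifespan is exponentially long for weak noise and initial data of any size. We also prove two-dimensional global well-posedness, with no smallness assumption, for every Hurst parameter greater than $1/2$. The previous threshold was $3/4$.

## 1. Introduction

Let $d\in\{2,3\}$ and $\mathcal O=\mathbb T^{d-1}\times(0,1)$, with coordinates $(x,z)$. We write vectors as $v=(v',v_d)$ and identify a tangential field $U$ with $(U,0)$. We study

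$$\partial_tu+u\cdot\nabla u+\nabla\pi=\Delta u,\quad \operatorname{div}u=0,\quad u|_{z=0}=U,\quad u|_{z=1}=0,\quad u(0)=u_0, \tag{1}$$

where the wall velocity $U(t,x)$ is a noise. As usual, $H$ is the space of divergence-free $L^2$ fields with zero normal trace, and $V=H\cap H^1_0$.

### Previous results

Da Prato and Zabczyk [10] showed that with Dirichlet white noise even the heat equation has no $L^2$-valued solution. Scalar equations were later solved in weighted spaces and spaces of distributions [3, 7]. For the two-dimensional Navier–Stokes equations, Agresti and Luongo [2] treated white noise in a Neumann-type condition, which is one derivative less singular.

The best result for Dirichlet noise is due to Agresti, Blessing and Luongo [1]. They prove global well-posedness of (1) for $d=2$ and $U=g\dot W^{\mathcal H}$. Here $W^{\mathcal H}$ is a cylindrical fractional Brownian motion, $g$ is Hilbert–Schmidt into $H^{-s}(\mathbb T)$, $0\le s<\frac12$, and $\mathcal H>\frac34+\frac s2$.

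That work, like the deterministic theory of very weak solutions [4, 8], produces solutions with $u\otimes u$ integrable up to the wall. The Stokes flow has size $z^{2\mathcal H-2}$, so this integrability fails for $\mathcal H\le\frac34$, however smooth $g$ is. To my knowledge there is no earlier well-posedness result for (1) in that range.

### Results

Let $\beta_a$ be independent Brownian motions, extended by zero to $t<0$. Let $g_a:\mathbb T^{d-1}\to\mathbb R^{d-1}$ satisfy $\sum_a\|g_a\|_{C^m}<\infty$ for all $m$. Put

$$W=\sum_ag_a\beta_a,\qquad \sigma=\sum_a\|g_a\|_{L^\infty},\qquad \mathbf b=\sum_a\big(g_a\cdot\nabla_x g_a+2g_a\operatorname{div}_xg_a\big).$$

Take $0\le\rho\in C_c^\infty(0,1)$ with integral one, and let $\rho_\varepsilon=\varepsilon^{-1}\rho(\cdot/\varepsilon)$. With $\hat\rho(\omega)=\int e^{-i\omega t}\rho(t)\,dt$, define

$$c_\varepsilon=\frac1{2\pi}\int_1^\infty|\hat\rho(\varepsilon\omega)|^2\frac{d\omega}\omega=\frac1{2\pi}\log\frac1\varepsilon+O(1),$$

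$$\xi_\varepsilon=\rho_\varepsilon*\dot W,\qquad \zeta_\varepsilon=c_\varepsilon(\rho_\varepsilon*1_{t>0})\,\mathbf b .$$

Let $u^{\rm St}$ and $u^{\rm St}_\varepsilon=\rho_\varepsilon*u^{\rm St}$ be the linear Stokes flows started from rest, with wall velocities $\dot W$ and $\xi_\varepsilon$.

**Theorem 1 (white noise).** *There is an absolute constant $\sigma_0>0$ with the following properties. Let $d\in\{2,3\}$ and $u_0\in H^4(\mathcal O)\cap V$.*

*(a) If $\sigma\le\sigma_0$, then (1) with $U=\dot W$ has a unique maximal renormalised solution $u$, in the sense of Definition 5 with the data of Lemma 12. Its lifespan $\tau$ is an almost surely positive stopping time, and $u-u^{\rm St}\in C([0,\tau);L^2)$. Neither $u$ nor $\tau$ depends on $\rho$.*

*Let $u_\varepsilon$ be the strong solution of (1) with $U=\xi_\varepsilon+\zeta_\varepsilon$. For every $T$,*

$$\sup_{t\le T}\big\|(u_\varepsilon-u^{\rm St}_\varepsilon)-(u-u^{\rm St})\big\|_{L^2}\to0\quad\text{in probability on }\{\tau>T\},$$

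*where the supremum is read as $+\infty$ if $u_\varepsilon$ does not exist on $[0,T]$.*

*(b) Suppose that the strong solution of (1) with $U=0$ is global, as it always is for $d=2$. Let $\tau_\delta$ be the lifespan for the noise $\delta W$. There is $c>0$ such that, for all small $\delta$,*

$$\mathbf P\big(\tau_\delta\le e^{c/\delta^2}\big)\le e^{-c/\delta^2}.$$

**Theorem 2 (the counterterm is necessary).** *Suppose $\mathbf b\ne0$, and let $\sigma$ be arbitrary. Let $\tilde u_\varepsilon$ be Leray–Hopf solutions of (1) with $U=\xi_\varepsilon$. Then $\|\tilde u_\varepsilon-u^{\rm St}_\varepsilon\|_{L^2((0,T)\times\mathcal O)}\to\infty$ in probability for every $T>0$.*

**Theorem 3 (global well-posedness above white noise).** *Let $d=2$, $\frac12<\gamma<1$ and $T<\infty$. For $u_0\in H$ and smooth deterministic $W$ vanishing for $t\le0$, let $u$ be the Leray–Hopf solution of (1) with $U=\dot W$. The map $(u_0,W)\mapsto u$ extends to a map*

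$$H\times\{W\in C^\gamma([0,T];H^4(\mathbb T)):W(0)=0\}\to C([0,T];L^1(\mathcal O))$$

*that is Lipschitz on bounded sets. The extensions for different $\gamma$ agree, which determines them uniquely. For every smooth $\varphi\in V$,*

$$\int_{\mathcal O}(u(t)-u_0)\cdot\varphi=\int_0^t\!\!\int_{\mathcal O}\big(u\cdot\Delta\varphi+(u\cdot\nabla\varphi)\cdot u\big)+\int_{\mathbb T}W(t)\,\partial_z\varphi_1|_{z=0},$$

*and the integrals converge absolutely. In particular this applies pathwise to fractional noise with any $\mathcal H>\frac12$.*

For $d=2$ we have $\mathbf b=\frac32\partial_x\sum_ag_a^2$, so the counterterm vanishes exactly when the noise variance is constant along the wall. Its coefficient is that of Rayleigh's law of streaming [13]: an oscillation of amplitude $g(x)$ and frequency $\omega$ creates the mean slip $-\frac3{4\omega}gg'$. Summing over a flat spectrum gives the logarithm. Volfson and Viñals [15] found the corresponding low-frequency logarithm by formal perturbation theory. Divergent boundary counterterms for subcritical equations with bulk noise were found by Gerencsér and Hairer [11].

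**Scope.** White noise is invariant under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda\,\cdot)$. Thus $\sigma$ is the Reynolds number of the wall layer at every scale, and shortening the time interval does not reduce it. I do not treat large $\sigma$ in Theorem 1, and I do not prove that $\tau=\infty$ almost surely when $d=2$. The noise here is rougher in time than in [1], but more regular in $x$. For coefficients that are merely in $L^2(\mathbb T)$, the value $\mathcal H=\frac34$ is already scaling-critical.

### Method

We subtract an explicit wall layer, in the spirit of Da Prato and Debussche [9] and of [1]. Its self-interaction is not integrable, but the divergent part acts on test functions exactly like a boundary value. As in rough path theory [12], we treat this part as an additional datum.

The main difficulty is the linearisation around the layer. Its coefficient is $1/z$ times an unbounded Gaussian field, so Hardy's inequality cannot absorb it into the viscosity for any $\sigma>0$. We show by Gaussian concentration that large fluctuations amplify the tangential frequency $2^j$ by at most a small power of $2^j$. The linearised operator is therefore invertible with a small loss of tangential derivatives. The nonlinear term regains more than this loss.

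## 2. Preliminaries

Let $\mathbb P$ be the Leray projection and $A$ the no-slip Stokes operator. We refer to [14] for the classical theory. We write $\|\cdot\|$ for the norm of $L^2(\mathcal O)$ and $|\cdot|_s$ for the norm of $H^s_x=H^s(\mathbb T^{d-1})$.

The operator $\Lambda=(1-\Delta_x)^{1/2}$ commutes with $A$, and $\Lambda^2\lesssim A$. For $s,\alpha\in\mathbb R$, let $D^s_\alpha$ be the Hilbert space with norm $\|v\|_{s,\alpha}=\|\Lambda^sA^\alpha v\|$. Then $D^0_{-1/2}=V^*$, and

$$D^s_\alpha\subset D^{s+2b}_{\alpha-b}\quad(b\ge0),\qquad D^0_\alpha\subset H^{2\alpha}(\mathcal O)\quad(0\le\alpha\le1). \tag{2}$$

Fix

$$\theta=\tfrac1{100},\qquad\kappa=\theta/4 .$$

For $v\in H$ we have $v_d=-\int_0^z\operatorname{div}_xv'$. Hence the classical and fractional Hardy inequalities give, for $\varphi\in V$ and $b\ge0$,

$$\|\varphi/z\|\lesssim\|\nabla\varphi\|,\qquad\|z^{-2\kappa}v\|\lesssim\|v\|_{0,\kappa},\qquad\|z^{-1-b}v_d\|\lesssim\|z^{-b}\Lambda v\|. \tag{3}$$

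For a Banach space $E$, let $\mathcal C^\alpha(E)$ consist of the elements of $B^\alpha_{\infty,\infty}(\mathbb R;E)$ supported in $t\ge0$. We use Young's product rule: multiplication is bounded from $\mathcal C^{-\alpha}\times C^{\alpha'}$ to $\mathcal C^{-\alpha}$ when $0<\alpha<\alpha'<1$. The paraproduct proof [5, Ch. 2] applies to any bounded bilinear map of Banach spaces.

The solution spaces are

$$Z^s=Z^s_T=C^\theta([0,T];D^s_\theta).$$

Their elements are extended by constants outside $[0,T]$. All our constructions are causal. When working on $[0,T]$ we may therefore cut off the data smoothly between times $T+1$ and $T+2$, and we do so without comment. Constants in Sections 2 and 3 do not depend on $T$.

For $\lambda\ge0$, put $\mathcal S_\lambda G(t)=\int_0^te^{-(t-t')(A+\lambda)}G(t')\,dt'$ and $\mathcal S=\mathcal S_0$. Then

$$\|\mathcal S_\lambda G\|_{\mathcal C^{2\theta}(D^s_{\alpha+1-4\theta})}\lesssim(1+\lambda)^{-\theta}\|G\|_{\mathcal C^{-\theta}(D^s_\alpha)}. \tag{4}$$

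Indeed, by the spectral theorem the $l$-th $\omega$-derivative of the symbol $A^{1-4\theta}(i\omega+A+\lambda)^{-1}$ has norm $O((1+\lambda)^{-\theta}\langle\omega\rangle^{-3\theta-l})$. Its piece at $|\omega|\sim2^n$ therefore has a kernel of $L^1$ norm $O((1+\lambda)^{-\theta}2^{-3\theta n})$.

Finally, let $\chi_j$, $j\ge0$, be smooth radial Fourier multipliers in $x$ with $\sum_j\chi_j^2=1$ and $|\nabla_k\chi_j|\lesssim2^{-j}$. They are supported in $2^{j-1}\le|k|\le2^{j+1}$, or in $|k|\le2$ when $j=0$. Let $\Pi_j$ be the sharp projection onto that set of frequencies.

## 3. The renormalised equation

### The wall layer

For a tangential field $\xi(t,x)$, let $f(z)=\Gamma_z*_t\xi$, where

$$\Gamma_z(t)=\frac{z\,e^{-z^2/4t}}{2\sqrt\pi\,t^{3/2}}1_{t>0},\qquad\hat\Gamma_z(\omega)=e^{-\mu z},\quad\mu=\sqrt{i\omega}.$$

Thus $\partial_tf=\partial_z^2f$ and $f|_{z=0}=\xi$. Put

$$F=\int_0^zf,\qquad w=\mathbb Pf=f+p .$$

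**Lemma 4.** *Let $0<\gamma<1$, $\alpha\ge\gamma-1$ and $l\in\{0,1\}$. For $0<z\le1$,*

$$\|\partial_z^lf(z)\|_{\mathcal C^\alpha(H^m_x)}\lesssim z^{2\gamma-2-2\alpha-l}\|\xi\|_{\mathcal C^{\gamma-1}(H^m_x)}.$$

*For $\alpha=0$ the same bound holds in $L^\infty_t(H^m_x)$. The map $f\mapsto p$ is bounded from $L^1(0,1;H^{m+1}_x)$ to $C([0,1];H^m_x)$.*

*Proof.* On the block $|\omega|\sim2^n$, the symbol $(-\mu)^le^{-\mu z}$ has a kernel of $L^1$ norm $O(2^{nl/2}\exp(-cz2^{n/2}))$. For the lowest block, use $\|\partial_z^l\Gamma_z\|_{L^1}\lesssim z^{-l}$. Taking the weighted supremum over $n$, or the sum over $n$, gives the bounds on $f$.

Next, $p=\nabla\phi$, where $-\Delta\phi=\operatorname{div}_xf$ with homogeneous Neumann conditions. The mode $k=0$ of $p$ vanishes. For $k\ne0$ the Green function is

$$G_k(z,z')=\frac{\cosh(|k|\min(z,z'))\cosh(|k|(1-\max(z,z')))}{|k|\sinh|k|},$$

and $|k||G_k|+|\partial_zG_k|\lesssim1$. ∎

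### The equation for the remainder

Define

$$\langle B(v,\tilde v),\varphi\rangle=-\int_{\mathcal O}(v\cdot\nabla\varphi)\cdot\tilde v,\qquad L=B(f,\cdot)+B(\cdot,f),\qquad M=B(p,\cdot)+B(\cdot,p).$$

Suppose for the moment that $U=\xi+\zeta$, where $\xi$ and $\zeta$ are smooth and vanish for $t\le0$. Since $p$ is a gradient, so are $(\partial_t-\Delta)p$ and $p\cdot\nabla p$. Modulo gradients we therefore have $(\partial_t-\Delta)w=-\Delta_xf$ and $w\cdot\nabla w=N_0+N_1$, where

$$N_0=f\cdot\nabla_xf-(\operatorname{div}_xF)\,\partial_zf,$$

$$N_1=f\cdot\nabla_xp+p'\cdot\nabla_xf+(p_d+\operatorname{div}_xF)\,\partial_zf .$$

Define the *effective slip* $\eta$ by

$$\eta=\zeta-\Sigma[\xi],\qquad\Sigma[\xi]=\int_0^1zN_0\,dz. \tag{5}$$

The remainder $r=u-w$ takes values in $H$. It equals $\zeta-p$ at $z=0$ and $-w$ at $z=1$. Testing (1) with $\varphi\in D(A)$ and applying Green's formula gives

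$$\partial_tr+Ar+Lr+Mr+B(r,r)=\mathcal F:=\mathcal F_1+\mathcal F_2, \tag{6}$$

where

$$\langle\mathcal F_1,\varphi\rangle=\int_{\mathcal O}\Delta_xf\cdot\varphi-\int_{z=0}p\cdot\partial_z\varphi+\int_{z=1}w\cdot\partial_z\varphi,$$

$$\langle\mathcal F_2,\varphi\rangle=\int_{z=0}\eta\cdot\partial_z\varphi-\int_{\mathcal O}N_1\cdot\varphi-\int_{\mathcal O}N_0\cdot\big(\varphi-z\,\partial_z\varphi|_{z=0}\big).$$

The same computation shows that the Stokes flow with wall velocity $\xi$ is $w+\mathcal S\mathcal F_1$.

We now regard $\xi$ and $\eta$ as separate inputs. *Data* are pairs of tangential fields

$$(\xi,\eta)\in\bigcap_m\ \mathcal C^{-1/2-\kappa}(H^m_x)\times\mathcal C^{-2\kappa}(H^m_x),$$

with the corresponding Fréchet topology.

**Definition 5.** A *renormalised solution* on $[0,T]$ with data $(\xi,\eta)$ is $u=w+r$, where $r\in Z^2_T$ satisfies

$$\Psi(r):=r+\mathcal S\big(Lr+Mr+B(r,r)\big)-e^{-tA}u_0-\mathcal S\mathcal F=0 .$$

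For compactly supported test functions, (6) is the usual weak form of the Navier–Stokes equations, with $p\cdot\nabla p$ moved into the pressure. The next lemma shows that every term is defined.

**Lemma 6.** *For all data and all $s\in\mathbb R$:*

1. *$\mathcal F_1,\mathcal F_2\in\mathcal C^{-\theta}(D^s_{-7/8})$. They are continuous polynomials of degree at most two in the data, and vanish for zero data.*
2. *$\|L(t)v\|_{s-1,-1/2}+2^j\|[\chi_j,L(t)]v\|_{s-1,-1/2}\lesssim\|v\|_{s,\kappa}$, uniformly in $t$ and $j$.*
3. *$M$ is bounded from $Z^s$ to $\mathcal C^{-\theta}(D^s_{-1/2})$.*
4. *If $s\ge2$, then $\|B(v,\tilde v)\|_{s-1/2,-1/2}\lesssim\|v\|_{s,0}\|\tilde v\|_{s,0}$.*

*The constants in items 2 and 3 are proportional to a seminorm of $\xi$.*

*Proof.* Lemma 4 with $\gamma=\frac12-\kappa$ gives, with values in any $H^m_x$,

$$\|f(z)\|_{\mathcal C^{-2\kappa}}\lesssim z^{-1+2\kappa},\qquad\|f(z)\|_{L^\infty_t}\lesssim z^{-1-2\kappa},\qquad\|\partial_z^lf(z)\|_{\mathcal C^{3\kappa}}\lesssim z^{-1-l-8\kappa}.$$

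The first bound is integrable in $z$, so $F,p\in\mathcal C^{-2\kappa}(C([0,1];H^m_x))$. Also $p_d+\operatorname{div}_xF=-\int_0^z\operatorname{div}_xp'$ is $O(z)$ in $\mathcal C^{-2\kappa}(H^m_x)$.

*Item 1.* Young's rule gives

$$\|N_0(z)\|_{\mathcal C^{-2\kappa}(H^m_x)}\lesssim z^{-2-8\kappa},\qquad\|N_1(z)\|_{\mathcal C^{-2\kappa}(H^m_x)}\lesssim z^{-1-8\kappa}.$$

By (2), $D^0_{7/8}\subset C^{1,1/4}([0,1];L^2_x)$. For $\|\varphi\|_{0,7/8}\le1$ we thus have

$$|\partial_z\varphi|_0\lesssim1,\qquad|\varphi|_0\lesssim z,\qquad\big|\varphi-z\,\partial_z\varphi|_{z=0}\big|_0\lesssim z^{5/4}.$$

Since $8\kappa<\frac14$, all the integrals defining $\langle\mathcal F_i,\Lambda^s\varphi\rangle$ converge absolutely in norm.

*Item 2.* Since $f$ is tangential,

$$\langle Lv,\varphi\rangle=-\int_{\mathcal O}\big[(f\cdot\nabla_x\varphi)\cdot v+(v'\cdot\nabla_x\varphi')\cdot f+v_d\,f\cdot\partial_z\varphi'\big]. \tag{7}$$

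For $\varphi\in V$, the inequalities (3) give

$$|\langle Lv,\Lambda^{s-1}\varphi\rangle|\lesssim\int_0^1z^{-1-2\kappa}\big(|v|_s|\varphi|_0+|v_d|_{s-1}|\partial_z\varphi|_0\big)dz\lesssim\|v\|_{s,\kappa}\|\nabla\varphi\|.$$

In $[\chi_j,L]$, multiplication by $f$ is replaced by $[\chi_j,f]$. We have $|\chi_j(k)-\chi_j(k')|\lesssim2^{-j}|k-k'|$. So this commutator has norm $O(2^{-j}|f|_m)$ on $H^s_x$ and on $H^{s-1}_x$ for $m$ large, and the same estimate applies.

*Item 3.* By Young's rule, $p\otimes v\in\mathcal C^{-2\kappa}(L^2(0,1;H^s_x))$, because $\theta>2\kappa$.

*Item 4.* The fundamental theorem of calculus gives

$$\sup_z|\varphi|_{1/2}^2\lesssim\|\nabla\varphi\|^2,\qquad\sup_z|v_d|^2_{s-1/2}\le2\|\Lambda^sv_d\|\,\|\Lambda^{s-1}\partial_zv_d\|\lesssim\|v\|_{s,0}^2 .$$

Both $H^s_x$ and $H_x^{s-1/2}$ are algebras. Therefore

$$|\langle B(v,\tilde v),\Lambda^{s-1/2}\varphi\rangle|\lesssim\int_0^1|\tilde v|_s\big(|v'|_s|\varphi|_{1/2}+|v_d|_{s-1/2}|\partial_z\varphi|_0\big)dz\lesssim\|v\|_{s,0}\|\tilde v\|_{s,0}\|\nabla\varphi\|.\qquad∎$$

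By (2) and (4), $\mathcal S\mathcal F_i\in\mathcal C^{2\theta}(D^s_\theta)$ for all $s$. Since $D^s_{1/2-4\theta}\subset D_\theta^{s+9/10}$, we also obtain bounded maps

$$\begin{aligned}\mathcal S_\lambda L,\ \ 2^j\mathcal S_\lambda[\chi_j,L]&:Z^s\to Z^{s-1/10},\\ \mathcal S_\lambda M&:Z^s\to Z^{s+9/10},\\ \mathcal S_\lambda B&:Z^s\times Z^s\to Z^{s+2/5}\qquad(s\ge2).\end{aligned} \tag{8}$$

Their norms are $O((1+\lambda)^{-\theta})$, and their values are $2\theta$-Hölder in time.

**Consistency.** Let $\xi,\zeta$ be smooth, let $\eta$ be given by (5), and let $u_0\in H^4\cap V$. Then a renormalised solution is the strong solution of (1) with $U=\xi+\zeta$.

To see this, reverse the derivation of (6). It shows that $u$ is a very weak solution with $u\in C([0,T];D^2_0)$. Subtract a smooth divergence-free lift of $U$. By Lemma 6(4), the difference solves the no-slip Stokes problem with force in $L^\infty(D^{3/2}_{-1/2})$. Hence $\Lambda^{3/2}u\in L^\infty L^2\cap L^2H^1$, and so $u\in L^4(0,T;L^\infty)$. A finite-energy solution in this Serrin class is the strong solution.

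## 4. The linearised equation

By (8), $\mathcal SL$ loses derivatives, so we cannot invert $1+\mathcal SL$ by a Neumann series. We use the following condition instead. The absolute constant $\delta_0>0$ is fixed in the proof of Lemma 8.

**Definition 7.** The field $\xi$ is *$K$-stable* on $[0,T]$ if there are functions $X_j(t)\ge0$, $j\ge0$, such that

$$|f(t,x,z)|\le X_j(t)\,(z^{-1}+2^j)+\delta_02^{-j}z^{-2}\quad\text{a.e.}, \tag{9}$$

$$4^j\int_{t_1}^{t_2}X_j^2\,dt\le\delta_0^2\big(4^j(t_2-t_1)+j\big)+K\qquad(0\le t_1\le t_2\le T). \tag{10}$$

**Lemma 8.** *If $\xi$ is $K$-stable, then $1+\mathcal S_\lambda\Pi_jL$ has an inverse $\mathcal G_j$ on $\Pi_jZ^0$, and $\|\mathcal G_j\|\le C2^{j/5}$. The constant depends only on upper bounds for $K$ and for a seminorm of $\xi$.*

*Proof.* For fixed $j$ and large $\lambda$, invertibility follows from (8). Multiplication by exponentials in $t$ conjugates the operators for different $\lambda$, so the inverse exists for all $\lambda\ge0$. It remains to bound it.

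For $v\in\Pi_jV$, Poincaré's inequality and (3) give

$$2^j\|v\|+\|v/z\|\lesssim\|\nabla v\|,\qquad\|v_d/z\|\lesssim2^j\|v\|,\qquad\|v_d/z^2\|\lesssim2^j\|\nabla v\|.$$

Combining these with (7) and (9), we get, with absolute constants,

$$\begin{aligned}|\langle Lv,v\rangle|&\lesssim\int_0^1\|f\|_{L^\infty_x}\big(2^j|v|_0^2+|v_d|_0|\partial_zv|_0\big)dz\\&\lesssim2^jX_j\|v\|\|\nabla v\|+\delta_0\|\nabla v\|^2.\end{aligned} \tag{11}$$

Let $y\in\Pi_jZ^0$, $e=\mathcal G_jy$ and $v=y-e$. Then $v=\mathcal S_\lambda\Pi_jLe$ belongs to $L^2V\cap H^1V^*$ and solves

$$\partial_tv+(A+\lambda)v+\Pi_jLv=\Pi_jLy,\qquad v(0)=0 .$$

For small $\delta_0$, the energy identity and (11) give absolute constants $c_1,C_1>0$ such that

$$\frac d{dt}\|v\|^2\le4^j(C_1X_j^2-2c_1)\|v\|^2+C_1\|Ly\|_{V^*}^2 .$$

We fix $\delta_0$ so that also $C_1\delta_0^2\le\min(c_1,2\theta\log2)$. By (10), the Gronwall factor between times $t_1$ and $t_2$ is then at most

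$$e^{C_1K}\,2^{2\theta j}\,e^{-c_14^j(t_2-t_1)} .$$

Lemma 6(2) gives $\|Ly\|_{V^*}\lesssim2^j\|y\|_{Z^0}$. Integrating in time, we conclude that

$$\sup_t\|e\|\le\sup_t(\|y\|+\|v\|)\lesssim2^{\theta j}\|y\|_{Z^0}.$$

Now use $e=y-\mathcal S_\lambda\Pi_jLe$, together with (4), Lemma 6(2) and interpolation. Since $\kappa=\theta/4$,

$$\|e\|_{Z^0}\le\|y\|_{Z^0}+C2^{j/10}\sup_t\|e\|_{0,\kappa}\le\|y\|_{Z^0}+C2^{j/10}\big(\sup_t\|e\|\big)^{3/4}\|e\|_{Z^0}^{1/4}.$$

Hence $\|e\|_{Z^0}\lesssim2^{(2/15+\theta)j}\|y\|_{Z^0}$, and $\frac2{15}+\theta<\frac15$. ∎

**Proposition 9.** *Let $\xi$ be $K$-stable on $[0,T]$, let $s\ge2$, and let $\bar r\in Z^s$. Put*

$$\mathcal T_{\bar r}=1+\mathcal S\big(L+M+B(\bar r,\cdot)+B(\cdot,\bar r)\big).$$

*Then $\mathcal T_{\bar r}$ is injective on $Z^s$. For $y\in Z^{s+1/4}$, the equation $\mathcal T_{\bar r}v=y$ has a solution satisfying*

$$\|v\|_{Z^s}\le C\|y\|_{Z^{s+1/4}}.$$

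*The constant depends only on $s$ and on upper bounds for $T$, $K$, $\|\bar r\|_{Z^s}$ and a seminorm of $\xi$. If $\bar r=0$, $K\le1$ and that seminorm is sufficiently small, then $C$ is independent of $T$.*

*Proof.* Write $R=M+B(\bar r,\cdot)+B(\cdot,\bar r)$. After conjugation by $e^{-\lambda t}$, it suffices to treat $\mathcal T=1+\mathcal S_\lambda(L+R)$. By Lemma 8,

$$\mathcal G=\sum_j\chi_j\mathcal G_j\chi_j$$

is bounded from $Z^{s'+1/4}$ to $Z^{s'}$ for every $s'$, uniformly in $\lambda$. Using $\chi_j=\chi_j\Pi_j$ and $\sum_j\chi_j^2=1$, we find

$$\mathcal T\mathcal G=1+\sum_j\mathcal S_\lambda[L,\chi_j]\mathcal G_j\chi_j+\mathcal S_\lambda R\,\mathcal G,$$

$$\mathcal G\mathcal T=1+\sum_j\chi_j\mathcal G_j\Pi_j\mathcal S_\lambda[\chi_j,L]+\mathcal G\,\mathcal S_\lambda R .$$

By (8), the $j$-th term of either sum has norm $O((1+\lambda)^{-\theta}2^{(1/5+1/10-1)j})$ on every $Z^{s'}$. Also $\mathcal S_\lambda R:Z^s\to Z^{s+1/4}$ has norm $O((1+\lambda)^{-\theta})$.

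For large $\lambda$ it follows that $\|\mathcal T\mathcal G-1\|\le\frac12$ on $Z^{s+1/4}$ and $\|\mathcal G\mathcal T-1\|\le\frac12$ on $Z^s$. The first bound gives existence and the estimate. The second gives injectivity.

If $\bar r=0$, every error term carries a factor of a seminorm of $\xi$. When that seminorm is small and $K\le1$, we may take $\lambda=0$, and then no constant depends on $T$. ∎

## 5. Deterministic well-posedness

**Proposition 10.** *Let $u_0\in H^4\cap V$. Let $(\xi,\eta)$ be data such that, on each $[0,T]$, $\xi$ is $K$-stable for some $K$. There is $\tau\in(0,\infty]$ such that a renormalised solution exists on $[0,T]$ exactly when $T<\tau$. This solution is unique.*

*Suppose further that $T<\tau$, that $(\xi_n,\eta_n)\to(\xi,\eta)$, and that $u_{0,n}\to u_0$ in $H^4\cap V$. If the $\xi_n$ are $K$-stable on $[0,T]$ with a common $K$, then for large $n$ the corresponding solutions exist on $[0,T]$, and $r_n\to r$ in $Z^2_T$.*

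*Proof.* By (2), $u_0\in D^3_{1/2}\subset D^{7/2}_{3\theta}$. Hence

$$y:=e^{-tA}u_0+\mathcal S\mathcal F\in C^{2\theta}([0,T];D_\theta^{7/2}).$$

*Uniqueness.* Two solutions satisfy $\mathcal T_{(r_1+r_2)/2}(r_1-r_2)=0$, so $r_1=r_2$.

*Regularity.* Suppose a solution lies in $Z^s$ with $2\le s\le3$. Then $\mathcal T_0r=y-\mathcal SB(r,r)\in Z^{s+2/5}$, and Proposition 9 gives $r\in Z^{s+3/20}$. Iterating, every solution lies in $Z^3$.

*Correcting an approximate solution.* Let $\bar r\in Z^3$, so that $\Psi(\bar r)\in Z^{9/4}$. For $e\in Z^2$, the equation $\Psi(\bar r+e)=0$ is equivalent to

$$e=-\mathcal T_{\bar r}^{-1}\big(\Psi(\bar r)+\mathcal SB(e,e)\big). \tag{12}$$

Since $\frac25>\frac14$, the bilinear map $\mathcal T_{\bar r}^{-1}\mathcal SB$ is bounded on $Z^2$. Suppose $\|\Psi(\bar r)\|_{Z^{9/4}}$ is small in terms of the constant in Proposition 9. Then the contraction principle solves (12), with $\|e\|_{Z^2}\lesssim\|\Psi(\bar r)\|_{Z^{9/4}}$.

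*Existence and continuation.* Let $\bar r$ be a solution on $[0,T_0]$, extended by its final value. For $T_0=0$, take $\bar r=u_0$. Then $\Psi(\bar r)$ vanishes on $[0,T_0]$, and by (8) it is $2\theta$-Hölder on $[T_0,T_0+1]$ with values in $D_\theta^{9/4}$. Its norm in $Z^{9/4}_{T_0+h}$ is therefore $O(h^\theta)$. So a solution exists on $[0,T_0+h]$ for small $h>0$. This proves the first assertion.

*Continuity.* Let $\Psi_n$ be the map associated with the $n$-th data. Since $r\in Z^3$, Lemma 6 and (8) give $\Psi_n(r)=\Psi_n(r)-\Psi(r)\to0$ in $Z^{9/4}$. The constants of Proposition 9 are uniform in $n$. Apply (12) to $\Psi_n$ with $\bar r=r$. ∎

## 6. Two Gaussian estimates

Almost surely, $\dot W\in\mathcal C^{-1/2-\kappa}(H^m_x)$ locally in time for every $m$, and $\xi_\varepsilon\to\dot W$ in these spaces. For $\xi=\dot W$ we have $f=\sum_ag_ah_a$, where $h_a(z)=\Gamma_z*\dot\beta_a$.

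**Lemma 11.** *There are absolute constants $\sigma_0,C>0$ with the following property. Let $\sigma\le\sigma_0$, $T\ge1$ and $y\ge0$. With probability at least $1-CT^2e^{-y}$, the fields $\dot W$ and $\xi_\varepsilon$, for all $\varepsilon$, are $K$-stable on $[0,T]$ with $K=C\sigma^2(1+y)$.*

*Proof.* Define

$$X_{j,a}(t)=\sup_{0<z\le1}\frac{\big(|h_a(t,z)|-2^{-j}z^{-2}\big)_+}{z^{-1}+2^j},\qquad X_j=\sum_a\|g_a\|_{L^\infty}X_{j,a}.$$

Then (9) holds if $\sigma\le\delta_0$. We prove (10) in three steps.

*Second moment.* Itô's isometry and scaling give $\mathbf E|\partial_z^lh_a|^2\lesssim z^{-2-2l}$ for $l=0,1$. By the fundamental theorem of calculus, the variables

$$m_n=\sup_{2^{-n-1}\le z\le2^{-n}}z|h_a(t,z)|$$

are bounded in $L^4(\mathbf P)$, uniformly in $n$ and $t$. Moreover

$$X_{j,a}\le\sup_n\frac{(m_n-2^{n-j})_+}{1+2^{j-n-1}}\le\sum_{n<j}2^{n-j+1}m_n+\sum_{n\ge j}2^{j-n}m_n^2 .$$

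Hence $\mathbf EX_j(t)^2\lesssim\sigma^2$, uniformly in $j$ and $t$.

*Lipschitz bound.* We have $\Gamma_z(t)=z^{-2}\Gamma_1(t/z^2)$ and $\Gamma_1(t)\lesssim(1+|t|)^{-3/2}$. Therefore $\sup_z|\Gamma_z*\ell|\lesssim\ell^*$, where $\ell^*$ is the Hardy–Littlewood maximal function. A shift $\dot\beta_a\mapsto\dot\beta_a+\ell_a$ thus changes $X_{j,a}$ by at most $C2^{-j}\ell_a^*$. By the $L^2$ maximal inequality, the functional

$$2^j\|X_j\|_{L^2(t_1,t_2)}$$

is $C\sigma$-Lipschitz in the Cameron–Martin norm, uniformly in $j,t_1,t_2$.

*Concentration.* The mean of this functional is at most $C\sigma2^j\sqrt{t_2-t_1}$. A functional that is $\Lambda_0$-Lipschitz in the Cameron–Martin norm exceeds its mean by $\Lambda_0\sqrt{2y}$ with probability at most $2e^{-y}$ [6, §4.5]. Consequently

$$\mathbf P\Big(4^j\int_{t_1}^{t_2}X_j^2>C\sigma^2\big(4^j(t_2-t_1)+4j+y\big)\Big)\le2e^{-4j-y}.$$

Sum this over $t_1,t_2\in4^{-j}\mathbb Z\cap[0,T+1]$ and over $j$. Since $16<e^4$, the total is at most $CT^2e^{-y}$. Enlarging an arbitrary interval to a grid interval increases $4^j(t_2-t_1)$ by at most $2$. This proves (10) when $\sigma_0$ is small.

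For $\xi_\varepsilon$, use $\rho_\varepsilon*X_j$, with $X_j=0$ for $t<0$. Inequality (9) is preserved because $\rho\ge0$, and (10) is preserved by Jensen's inequality. ∎

**Lemma 12.** *For any $\sigma$, the effective slips $\eta_\varepsilon=\zeta_\varepsilon-\Sigma[\xi_\varepsilon]$ converge in probability in $\mathcal C^{-2\kappa}(H^m_x)$, locally in time, for every $m$. The limit $\eta$ is adapted and does not depend on $\rho$. Its norm on any unit time interval has $L^q(\mathbf P)$ norm at most $C_mq$ for $q\ge2$, uniformly in the interval.*

The data associated with white noise are $(\dot W,\eta)$.

*Proof.* With $h_a^\varepsilon=\rho_\varepsilon*h_a$, we have

$$\Sigma[\xi_\varepsilon]=\sum_{a,b}\big[(g_a\cdot\nabla_xg_b)\,I^\varepsilon_{ab}+(\operatorname{div}_xg_a)\,g_b\,J^\varepsilon_{ab}\big],$$

where

$$I_{ab}^\varepsilon=\int_0^1z\,h_a^\varepsilon h_b^\varepsilon\,dz,\qquad J_{ab}^\varepsilon=-\int_0^1z\Big(\int_0^zh_a^\varepsilon\Big)\partial_zh_b^\varepsilon\,dz .$$

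The coefficients are summable in every $H^m_x$. It therefore suffices to treat

$$I^\varepsilon_{ab}-\delta_{ab}\,c_\varepsilon\,\rho_\varepsilon*1_{t>0}\qquad\text{and}\qquad J^\varepsilon_{ab}-2\delta_{ab}\,c_\varepsilon\,\rho_\varepsilon*1_{t>0},$$

uniformly in $a$ and $b$.

Both $I^\varepsilon_{ab}$ and $J^\varepsilon_{ab}$ are bilinear in $(\dot\beta_a,\dot\beta_b)$. Their kernels have the form $k^\varepsilon(t-t_1,t-t_2)$, with $k^\varepsilon=(\rho_\varepsilon\otimes\rho_\varepsilon)*k$. Writing $\mu_l=\sqrt{i\omega_l}$,

$$\hat k_I=\int_0^1z\,e^{-(\mu_1+\mu_2)z}dz,\qquad\hat k_J=\int_0^1z\,\frac{1-e^{-\mu_1z}}{\mu_1}\,\mu_2e^{-\mu_2z}dz .$$

Since $\operatorname{Re}\mu_l=|\mu_l|/\sqrt2$, both satisfy $|\hat k|^2\lesssim\langle\omega_1\rangle^{-1}\langle\omega_2\rangle^{-1}$.

*Fluctuations.* The centred processes are double Wiener integrals. Taking the $n$-th Littlewood–Paley block in time restricts the symbol to $|\omega_1+\omega_2|\lesssim2^n$. Restricting the kernel to $t_1,t_2>0$ only decreases its $L^2$ norm. By the isometry and Plancherel's theorem, the variance of the block at any time is at most a constant times

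$$\iint_{|\omega_1+\omega_2|\lesssim2^n}\big(\langle\omega_1\rangle\langle\omega_2\rangle\big)^{-1+\kappa}d\omega_1d\omega_2\lesssim2^{2\kappa n}.$$

This includes the case $\varepsilon=0$, which defines the limit. We also have

$$|\hat\rho(\varepsilon\omega_1)\hat\rho(\varepsilon\omega_2)-1|^2\lesssim\big(\varepsilon\langle\omega_1\rangle\langle\omega_2\rangle\big)^\kappa,$$

so the block of the difference from the limit has variance $O(\varepsilon^\kappa2^{2\kappa n})$.

By hypercontractivity, the corresponding $L^q(\mathbf P)$ norms are $O(q2^{\kappa n})$ and $O(q\varepsilon^{\kappa/2}2^{\kappa n})$. For $q\ge2/\kappa$, the embedding $B^{-3\kappa/2}_{q,q}\subset B^{-2\kappa}_{\infty,\infty}$ now gives the local convergence and the moment bound for the centred parts.

*Means.* For $t>0$ the mean is $\delta_{ab}$ times

$$\int_0^tk^\varepsilon(t',t')\,dt'=\frac1{2\pi}\int_{\mathbb R}\operatorname{Re}\hat k(\omega,-\omega)\,|\hat\rho(\varepsilon\omega)|^2d\omega-\int_t^\infty k^\varepsilon(t',t')\,dt'. \tag{13}$$

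For $|\omega|\ge1$, up to errors $O(e^{-c\sqrt{|\omega|}})$,

$$\hat k_I(\omega,-\omega)=\frac1{(\mu+\bar\mu)^2}=\frac1{2|\omega|},\qquad\hat k_J(\omega,-\omega)=\frac1{|\omega|}-\frac{\bar\mu}{\mu}\,\frac1{2|\omega|}.$$

The ratio $\bar\mu/\mu$ is purely imaginary. So the first term on the right of (13) is $c_\varepsilon+C_I+o(1)$ for $I$, and $2c_\varepsilon+C_J+o(1)$ for $J$. The constants $C_I,C_J$ do not depend on $\rho$.

For the last term of (13), let $\Theta(t)=\min(t^{-1/2},t^{-3/2})1_{t>0}$. The formula for $\Gamma$ gives

$$\sup_{z\le1}z\Gamma_z+\int_0^1\Gamma_z\,dz+\int_0^1z|\partial_z\Gamma_z|\,dz\lesssim\Theta .$$

Hence $|k|\lesssim\Theta\otimes\Theta$. Also $\rho_\varepsilon*\Theta\lesssim\Theta$ uniformly in $\varepsilon\le1$, so $|k^\varepsilon(t,t)|\lesssim\Theta(t)^2$. The last term of (13) therefore converges pointwise to a limit independent of $\rho$, and it is dominated by $C\log(2+1/t)$. It converges in $L^q_{\rm loc}[0,\infty)$ for every finite $q$.

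Finally, $c_\varepsilon(\rho_\varepsilon*1_{t>0}-1_{t>0})\to0$ in $L^q$. Since $L^q\subset B^{-1/q}_{\infty,\infty}$, the proof is complete. ∎

## 7. Proofs of Theorems 1 and 2

### Proof of Theorem 1(a)

By Lemmas 11 and 12, Proposition 10 applies almost surely to $(\dot W,\eta)$. It gives $u=w+r$ and $\tau>0$, and neither depends on $\rho$.

For fixed $K$ and $T$, the set of $K$-stable data is closed, as one sees by taking weak $L^2$ limits of the $X_j$. By Proposition 10, the data with a solution on $[0,T]$ form a relatively open subset, on which the solution map is continuous. Together with causality, this shows that $r$ is adapted and that $\tau$ is a stopping time for the usual augmented filtration.

Every sequence $\varepsilon\to0$ has a subsequence along which $(\xi_\varepsilon,\eta_\varepsilon)\to(\dot W,\eta)$ almost surely. The $\xi_\varepsilon$ have a common stability constant. On $\{\tau>T\}$, Proposition 10 thus gives solutions $r_\varepsilon\to r$ in $Z^2_T$ along that subsequence. By the consistency statement in Section 3, $u_\varepsilon=w_\varepsilon+r_\varepsilon$. Therefore

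$$u_\varepsilon-u_\varepsilon^{\rm St}=r_\varepsilon-\mathcal S\mathcal F_1(\xi_\varepsilon)\ \to\ r-\mathcal S\mathcal F_1(\dot W)=u-u^{\rm St}\quad\text{in }Z_T^2.\qquad∎$$

### Proof of Theorem 1(b)

All constants in this proof are independent of $T$. Let $\bar u$ be the global strong solution with $U=0$. It is classical that $\|A\bar u(t)\|$ is bounded and tends to zero. The function $\bar u$ is a zero of

$$\Phi_0(r)=r-e^{-tA}u_0+\mathcal SB(r,r),$$

and it is bounded in $Z^2_T$ by (4) and Lemma 6(4).

The derivative $D\Phi_0(\bar u)$ is invertible on $Z^2_T$, by (8) and conjugation with $e^{-\lambda t}$. We claim that its inverse is bounded uniformly in $T$. If $D\Phi_0(\bar u)v=y$, the embedding $D^{3/2}_{-1/2}\subset D^2_{-3/4}$ gives

$$\|v(t)\|_{2,0}\lesssim\|y\|_{Z^2}+\int_0^t(t-t')^{-3/4}e^{-c(t-t')}\|A\bar u(t')\|\,\|v(t')\|_{2,0}\,dt' .$$

Apply the singular Gronwall inequality on a fixed initial interval. After that interval $\|A\bar u\|$ is small, and the integral can be absorbed. This gives $\sup_t\|v\|_{2,0}\lesssim\|y\|_{Z^2}$. The equation, (4) and Lemma 6(4) then give $\|v\|_{Z^2}\lesssim\|y\|_{Z^2}$, which proves the claim.

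The data for the noise $\delta W$ are $(\delta\dot W,\delta^2\eta)$. Let $E$ be the event that $\delta\dot W$ is $1$-stable on $[0,T]$ and that the finitely many relevant seminorms of the data are at most $a$. Here $a>0$ is a small constant.

On $E$, Proposition 9 gives a uniformly bounded operator $\mathcal R=\mathcal T_0^{-1}:Z^{9/4}\to Z^2$. By (8),

$$\mathcal R-1=-\mathcal R\,\mathcal S(L+M):Z^{12/5}\to Z^2$$

has norm $O(a)$. Renormalised solutions are the zeros of

$$\Phi(r)=r-\mathcal R\big(e^{-tA}u_0+\mathcal S\mathcal F-\mathcal SB(r,r)\big).$$

The difference $\Phi-\Phi_0$ is $O(a)$ in $C^1$ on bounded subsets of $Z^2$. For $a$ small, $r\mapsto r-D\Phi_0(\bar u)^{-1}\Phi(r)$ is therefore a contraction on a small ball around $\bar u$. Thus $\tau_\delta>T$ on $E$.

To estimate $\mathbf P(E^c)$, apply Lemma 11 with $y$ a small multiple of $\delta^{-2}$. On each of the $O(T)$ unit intervals, use the Gaussian tails of $\dot W$ and the exponential tails of $\eta$ given by Lemma 12. This yields $\mathbf P(E^c)\le CT^2e^{-c'/\delta^2}$. Take $T=e^{c/\delta^2}$ with $c=c'/4$. ∎

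### Proof of Theorem 2

The field $r=\tilde u_\varepsilon-w_\varepsilon$ satisfies (6) against smooth test functions, with data $(\xi_\varepsilon,\eta_\varepsilon-\zeta_\varepsilon)$. Put $R_\varepsilon=\|r\|_{L^2((0,T)\times\mathcal O)}$. Since $u_\varepsilon^{\rm St}-w_\varepsilon$ converges in $Z^2_T$, it suffices to show that $R_\varepsilon\to\infty$ in probability.

Test (6) with $\psi(t)\varphi$, where $\psi\in C_c^\infty(0,T)$ has integral one and

$$\varphi=\big(P'(z)\,\mathbf b,\,-P(z)\operatorname{div}_x\mathbf b\big),\qquad P(z)=\tfrac12z^2(1-z)^2 .$$

Then $\varphi\in D(A)$ and $\partial_z\varphi|_{z=0}=\mathbf b$. For small $\varepsilon$, the right side of (6) contributes $-c_\varepsilon|\mathbf b|_0^2$, plus a term that is bounded in probability by Lemmas 6 and 12.

On the left side, the terms $\partial_tr$, $Ar$ and $B(r,r)$ contribute $O(R_\varepsilon+R_\varepsilon^2)$.

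For the term $Lr$, use (7) with $\nabla_x\varphi=O(z)$ and $|r_d|_{-1}\le z^{1/2}\|r\|$. This gives

$$|\langle Lr,\varphi\rangle|\le C\int_0^1z^{-1-2\kappa}\big(z|r|_0+|r_d|_{-1}\big)dz\le C'\|r\|,$$

where the constants are almost surely bounded in $\varepsilon$.

For the term $Mr$, we have $|\langle Mr,\varphi\rangle|\lesssim\|p_\varepsilon\|\|r\|$. Lemma 4, Itô's isometry and the bound $\int_0^1|e^{-\mu z}|dz\lesssim\langle\omega\rangle^{-1/2}$ give

$$\mathbf E\|p_\varepsilon(t)\|^2\lesssim\int_{\mathbb R}|\hat\rho(\varepsilon\omega)|^2\langle\omega\rangle^{-1}d\omega\lesssim c_\varepsilon .$$

Altogether,

$$c_\varepsilon|\mathbf b|_0^2\le\Xi_\varepsilon\big(1+\sqrt{c_\varepsilon}\,R_\varepsilon+R_\varepsilon^2\big),$$

with $\Xi_\varepsilon$ bounded in probability. Since $c_\varepsilon\to\infty$, we get $\mathbf P(R_\varepsilon\le R)\to0$ for every fixed $R$. ∎

## 8. Proof of Theorem 3

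We may assume $\gamma\le\frac34$. Put $\alpha=2\gamma-1\in(0,\frac12]$ and $\xi=\dot W$. Lemma 4 gives, uniformly in time,

$$|\partial_z^lf|_4\lesssim z^{\alpha-1-l},\qquad|F|_4\lesssim z^\alpha,\qquad|p|_3\lesssim1 .$$

Applied with a small positive time exponent, it also gives $w\in C([0,T];L^1)$.

It follows that $|N_0|_3\lesssim z^{2\alpha-2}$. So the integral defining $\Sigma[\xi]$ converges absolutely in $L^\infty_t(H^3_x)$, and we can take $\zeta=0$ and $\eta=-\Sigma[\xi]$.

The proof of Lemma 6(1) loses two derivatives in $x$, so $Q=\mathcal S\mathcal F$ belongs to $Z^2_T$. The proofs of items 2–4 then give

$$G:=-(L+M)Q-B(Q,Q)\in L^\infty(0,T;V^*).$$

Put $\bar w=w+Q$ and seek $u=\bar w+v$. Equation (6) becomes

$$\partial_tv+Av+B(v,v)+B(\bar w,v)+B(v,\bar w)=G,\qquad v(0)=u_0. \tag{14}$$

For $v\in V$, Hölder's inequality gives

$$\|z^{\alpha-1}v\|\le\|v\|^\alpha\|v/z\|^{1-\alpha},$$

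and

$$\|Q\otimes v\|\le\|Q\|_{L^2_zL^\infty_x}\|v\|_{L^\infty_zL^2_x}\lesssim\|v\|^{1/2}\|\nabla v\|^{1/2}.$$

With the inequalities of Hardy and Poincaré, these yield

$$\|B(\bar w,v)+B(v,\bar w)\|_{V^*}\le C\|v\|^\alpha\|\nabla v\|^{1-\alpha}. \tag{15}$$

Since $\alpha>0$ and $\langle B(v,v),v\rangle=0$, the Galerkin approximations of (14) satisfy

$$\frac d{dt}\|v\|^2+\|\nabla v\|^2\le C(1+\|v\|^2).$$

By (15) and Ladyzhenskaya's inequality, their time derivatives are bounded in $L^2V^*$. The Aubin–Lions lemma gives a solution $v\in C([0,T];H)\cap L^2(0,T;V)$.

Let $\tilde v$ be such a solution for a second input $(\tilde u_0,\tilde W)$. The fields $f,p,Q,G$ are continuous polynomials in $W$, in the norms used above. The energy estimate for $e=v-\tilde v$ therefore reads

$$\frac d{dt}\|e\|^2+\|\nabla e\|^2\le C\big(1+\|\nabla v\|^2+\|\nabla\tilde v\|^2\big)\big(\|e\|^2+\|W-\tilde W\|_{C^\gamma H^4}^2\big),$$

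with $C$ uniform on bounded sets. Gronwall's lemma gives uniqueness for (14) and Lipschitz dependence.

For smooth $W$, the field $Q$ solves a Stokes problem with smooth data vanishing for $t\le0$. So $\bar w$ is smooth, and $u$ is the Leray–Hopf solution. The construction does not depend on $\gamma$. Moreover $\rho_\varepsilon*W$, also smoothed in $x$, converges to $W$ in $C^{\gamma'}H^4$ for every $\gamma'<\gamma$. This proves that the extension is unique.

It remains to pass to the limit in the weak formulation. Write $u=f+p+r$, where $r=Q+v$. For smooth $\varphi\in V$ we have $\partial_x\varphi=O(z)$. So the terms of $(u\cdot\nabla\varphi)\cdot u$ that contain $f$ are bounded by

$$C\big(z^{2\alpha-1}+z^{\alpha-1}+|r|+|r_2|/z\big).$$

This is integrable by (3), because $\Lambda r\in L^2((0,T)\times\mathcal O)$. The remaining terms are bounded by $C(1+|r|^2)$. The same bilinear bounds show that the integral depends continuously on $(u_0,W)$. The identity holds for smooth $W$, and hence for all $W$. ∎

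**Remark.** If $W$ is $\gamma$-Hölder with $\frac12<\gamma<1$ and smooth in $x$, then $|f|\le C2^{-\alpha j}(z^{-1}+2^j)$ for every $j$, with $\alpha=2\gamma-1$. So $\dot W$ is stable at every amplitude, with $X_j=C2^{-\alpha j}$. Proposition 10 then gives local well-posedness in three dimensions for every $\mathcal H>\frac12$, with no smallness condition and no counterterm.
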